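\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\hs}{\mathfrak h}
\newcommand{\calA}{\mathcal A}
\newcommand{\calC}{\mathcal C}
\newcommand{\calG}{\mathcal G}
\newcommand{\calH}{\mathcal H}
\newcommand{\calP}{\mathcal P}
\newcommand{\calQ}{\mathcal Q}
\newcommand{\calT}{\mathcal T}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Asymptotic laws in amenable and in finitely presented groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a finitely generated amenable group that satisfies no law, although for every $n\geq 10^4$ the Burnside law $x^n=1$ holds in it with probability $1$ in the sense of Amir, Blachar, Gerasimova and Kozma. The probability tends to $1$ along a set of times of upper logarithmic density $1$, simultaneously for all finitely supported non-degenerate random walks and for the balls of all Cayley graphs. For random walks there is a simple example. We also construct a finitely presented group that contains all finitely presented groups, and in which a fixed commutator law holds with limit probability $1$ under every such random walk.

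The first construction rests on a cubulation theorem for periodic quotients of hyperbolic groups, in which the exponent does not depend on the group. The second uses the Frobenius and Cartier operators in characteristic $2$.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{law} is a non-trivial element $w$ of a free group, and a group $G$ satisfies it if all values of $w$ in $G$ are trivial. When $G$ is finitely generated, a law can also be tested on random elements. We use the two standard ways of sampling them.
\begin{itemize}
\item \textbf{Balls.} For a finite symmetric generating set $S$, let $U_S(R)$ be the uniform measure on the ball $B_S(R)$.
\item \textbf{Random walks.} Let $X_t\sim\mu^{*t}$. Throughout the paper, the step distribution $\mu$ of a \emph{random walk} is finitely supported and non-degenerate, meaning that its support generates $G$ as a semigroup.
\end{itemize}
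Amir, Blachar, Gerasimova and Kozma \cite{ABGK} define the probability of a law as the limit superior of the resulting sequence of probabilities. They asked whether a law of probability $1$ must hold identically \cite[Question 13.3]{ABGK}. Goffer, Greenfeld and Olshanskii \cite{GG,GGO} showed that it need not. For large odd $n$ they built a group with a free subgroup in which the probability of $x^n=1$ converges to $1$; see also \cite{ABM}.

That group is given by an infinite presentation. Its probabilistic law is verified, for random walks, by mapping it onto a free Burnside group, which is non-amenable \cite{Adi,CST}. This leaves the following question.

\begin{question}\label{q}
Can a group that satisfies a law with probability $1$, but satisfies no law identically, be amenable? Can it be finitely presented?
\end{question}

The first part is of most interest for Burnside laws. It is a long-standing problem whether an infinite finitely generated group of finite exponent can be amenable. Elementary amenable groups do not solve even its probabilistic version: an infinite finitely generated one virtually maps onto $\mathbb Z$, so its torsion probability under a lazy symmetric walk stays away from $1$. Our main result solves the probabilistic version.

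\begin{mainthm}[An amenable asymptotic Burnside group]\label{A}
There is a two-generated amenable group $G$ that satisfies no law and has the following property. For every integer $n\geq 10^4$ there is a set $\calT_n\subseteq\mathbb N$ of upper logarithmic density $1$ such that:
\begin{enumerate}
\item for every random walk on $G$,
\[\lim_{t\to\infty,\ t\in\calT_n}\Pr(X_t^n=1)=1;\]
\item for every finite symmetric generating set $S$ of $G$,
\[\lim_{R\to\infty,\ R\in\calT_n}\Pr_{U_S(R)}(x^n=1)=1;\]
\item $G$ has a F\o lner sequence of sets consisting of solutions of $x^n=1$.
\end{enumerate}
\end{mainthm}

Thus all large Burnside laws, of either parity, have probability $1$ in one amenable group. Co-prime asymptotic exponents and oscillating probabilities were obtained in \cite{GGO} by separate constructions. Here they occur together, and they persist in a simple quotient.

\begin{mainthm}[A simple example]\label{B}
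There is an infinite two-generated simple amenable group for which (1) and (3) of Theorem \ref{A} hold. For every lazy random walk on it and every $n\geq10^4$, each number in $[0,1]$ is a partial limit of $\Pr(X_t^n=1)$.
\end{mainthm}

The second part of Question \ref{q} also has a positive answer, with a genuine limit. Put
\[u=[[x_1,x_2],[x_3,x_4]],\qquad w=[u,\;x_5ux_5^{-1}].\]

\begin{mainthm}[A finitely presented example]\label{C}
There is a finitely presented group $\Gamma$ that contains every finitely presented group, such that for every random walk on $\Gamma$ and independent copies $X^{(1)},\dots,X^{(5)}$ of it,
\[\lim_{t\to\infty}\Pr\big(w(X^{(1)}_t,\dots,X^{(5)}_t)=1\big)=1.\]
\end{mainthm}

Two things are not achieved here. We do not obtain an amenable group in which the probability of a Burnside law converges to $1$ along \emph{all} times, which is the convention of \cite{GGO}. Nor do we obtain Theorem \ref{C} for a Burnside law.

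\bigskip

The group of Theorem \ref{A} is a limit of cubulated hyperbolic groups, in which two kinds of quotients alternate. One creates a F\o lner set. It uses finite-index subgroups, supplied by Agol's theorem \cite{Ago}, and the height reduction of Agol, Groves and Manning \cite{AGM09}. The F\o lner sets resemble those in the amenable lacunary hyperbolic groups of \cite{OOS}. The other imposes $x^n=1$ on almost all elements in a long range of lengths.

The difficulty is that the second quotient must again be cubulated, for a fixed $n$, although the groups contain finite subgroups of uncontrolled size. Wise's malnormal special quotient theorem \cite{Wis} gives exponents that depend on the group and on the relators. Theorem \ref{thm:quotient} removes this dependence for generic relators. Extending walls across new relators is Wise's idea, and Futer and Wise \cite{FW} applied it to random quotients of torsion-free groups. We join walls a quarter of a relator apart rather than antipodally. This makes the new walls embed isometrically, and it works for odd $n$ as well.

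Theorem \ref{C} starts from the idea in \cite{ABGK} that elements of $F_2\wr\mathbb Z^5$ with disjoint supports commute. We replace the lamps by transvections, and disjointness by orthogonality. The pairing is so sparse that random vectors are orthogonal, and it is self-similar, so that finitely many commutation relations imply all the others. The proof uses Baumslag's metabelian groups \cite{Bau} and commutator calculations in the style of \cite{KM}.

\section{Geometric preliminaries}

\subsection{Walls}
A hyperbolic group is \emph{cubulated} if it acts properly and cocompactly on a CAT(0) cube complex. This is equivalent to being virtually compact special \cite{Ago,Wis}. Such a group is virtually torsion-free, and its quasiconvex subgroups are separable \cite{HW}. In particular, its quotient by a finite normal subgroup is cubulated.

\begin{definition}
A group is \emph{admissible} if it is non-elementary, hyperbolic and cubulated, and has no non-trivial finite normal subgroup.
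\end{definition}

A non-elementary cubulated hyperbolic group becomes admissible after factoring out its maximal finite normal subgroup, called its \emph{finite radical}.

Let $Y$ be a Cayley graph of a hyperbolic group $G$, with metric $d$ and balls $B(r)$ about $1$. For $\hs\subseteq G$, let $\partial\hs$ be the union of the edges with exactly one endpoint in $\hs$. A \emph{system of halfspaces} is a $G$-set $\calH$ of subsets of $G$, with repetitions allowed and closed under complements, such that:
\begin{enumerate}[label=(W\arabic*)]
\item each edge lies in $\partial\hs$ for boundedly many $\hs\in\calH$;
\item the sets $\partial\hs$ are non-empty and uniformly quasiconvex;
\item the number $\#(x,y)$ of halfspaces containing exactly one of $x,y$ tends to infinity with $d(x,y)$.
\end{enumerate}
By (W1), there are finitely many orbits of halfspaces, and the stabilizer of $\hs$ acts cocompactly on $\partial\hs$. A hyperbolic group with a system of halfspaces is cubulated \cite{Sag,HrW}. Conversely, an admissible group acts geometrically and essentially on a CAT(0) cube complex \cite{CS}. Pulling back halfspaces by an orbit map gives a system whose stabilizers have infinite index.

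\subsection{Projections}
For a geodesic $A$ in $Y$, let $\pi_A$ be a nearest-point projection to $A$, and put $d_A(x,y)=d(\pi_Ax,\pi_Ay)$. For $g$ of infinite order, let $\ell(g)$ be its stable translation length. Its \emph{axis} $A_g$ is an oriented geodesic from its repelling to its attracting fixed point. We abbreviate $\pi_{A_g},d_{A_g}$ to $\pi_g,d_g$.

The following standard facts follow by approximation by trees. Here $O(1)$ depends only on the hyperbolicity and quasiconvexity constants.
\begin{enumerate}[label=(T\arabic*)]
\item We have $d_A(x,y)\leq d(x,y)+O(1)$, and $\pi_A[x,y]$ lies within $O(1)$ of $[\pi_Ax,\pi_Ay]$. Unless $d_A(x,y)=O(1)$, the geodesic $[x,y]$ passes within $O(1)$ of $\pi_Ax$ and then of $\pi_Ay$.
\item For geodesics $A,A'$ and any $x$, either $\pi_Ax$ is within $O(1)$ of $\pi_A(A')$, or $\pi_{A'}x$ is within $O(1)$ of $\pi_{A'}(A)$.
\item For quasiconvex $Z$, the diameter of $\pi_A(Z)$ is, up to $O(1)$, the maximal length of a subsegment of $A$ lying within $O(1)$ of $Z$.
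\item For every $k$, the element $g^k$ moves each point of $A_g$ to within $O(1)$ of the point $k\ell(g)$ further along $A_g$.
\end{enumerate}

\subsection{Small cancellation}
Let $\mathcal R$ be a finite symmetrized set of geodesic words. A prefix $U$ of $R\in\mathcal R$ is an \emph{$\varepsilon$-piece} if some $R'\in\mathcal R$ has a prefix equal in $G$ to $yUz$, where $|y|,|z|\leq\varepsilon$ and $yRy^{-1}\neq R'$ in $G$. We need Olshanskii's version \cite{Ol} of Greendlinger's lemma, for the cancellation ratio $10^{-3}$.

\begin{lemma}[{\cite[Lemmas 4.6 and 4.8]{OOS}}]\label{lem:OOS}
There are $\varepsilon$ and $\rho_0$, depending only on $Y$, with the following property. Suppose that every $R\in\mathcal R$ has length at least $\rho_0$, and that its $\varepsilon$-pieces are shorter than $10^{-3}|R|$. Then $G/\langle\langle\mathcal R\rangle\rangle$ is hyperbolic. Moreover, every non-empty geodesic word representing an element of $\langle\langle\mathcal R\rangle\rangle$ has a subword equal in $G$ to $yUz$, where $|y|,|z|\leq\varepsilon$ and $U$ is a prefix of some $R\in\mathcal R$ with $|U|>0.977|R|$.
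\end{lemma}

\section{Burnside-type quotients of cubulated groups}\label{sec:quot}

In this section and the next, we fix an admissible group $G$, a Cayley graph $Y$, and a system of halfspaces $\calH$ with stabilizers of infinite index. We also fix elements $r_1,r_2$ of infinite order such that $\langle r_1\rangle$ and $\langle r_2\rangle$ are distinct maximal elementary subgroups. They exist because the finite radical is trivial \cite[\S3]{Ol}. The constants $O(1)$ depend only on these data, and $L$ is a number much larger than all of them.

\begin{definition}
An element $g$ is \emph{$L$-good} if $\ell(g)\geq L$ and, for all choices of axis and projection:
\begin{enumerate}[label=(G\arabic*)]
\item $\diam\pi_g(fA_g)\leq L$ for every $f\in G\setminus\langle g\rangle$;
\item $\diam\pi_g(Z)\leq L$ whenever $Z$ is a set $\partial\hs$ or a left coset of $\langle r_1\rangle$ or $\langle r_2\rangle$.
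\end{enumerate}
It is \emph{anchored} if $d(1,A_g)\leq L$.
\end{definition}

\begin{theorem}[Periodic quotients with a uniform exponent]\label{thm:quotient}
Let $L$ be large enough, let $\calG$ be a finite set of anchored $L$-good elements, and let $n\geq10^4$. Then $G$ has an admissible quotient in which $g^n=1$ for all $g\in\calG$, and into which $\calG\cup B(L)$ injects.
\end{theorem}

The rest of the section is devoted to the proof. Let $\calA$ be the set of conjugates of elements of $\calG^{\pm1}$. Put $K=\langle h^n:h\in\calA\rangle$, $\overline G=G/K$ and $\overline Y=K\backslash Y$. We give $h$ and $h^{-1}$ the same axis, with opposite orientations.

\subsection{Lifting geodesics}

\begin{lemma}\label{lem:pieces}
If $g,h\in\calA$ and $\langle g\rangle\neq\langle h\rangle$, then $\diam\pi_g(A_h)\leq3\min\{\ell(g),\ell(h)\}$.
\end{lemma}

\begin{proof}
By (T3), the diameter $D$ in question is symmetric in $g,h$ up to $O(1)$. So assume that $\ell(h)\leq\ell(g)$. Then $h\notin\langle g\rangle$. By (T3) and (T4), $\diam\pi_g(hA_g)\geq D-\ell(h)-O(1)$. Now (G1) gives $D\leq\ell(h)+L+O(1)$.
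\end{proof}

\begin{lemma}\label{lem:lift}
The group $\overline G$ is hyperbolic, and the following hold for $x,y\in G$.
\begin{enumerate}
\item If $\bar x=\bar y$ and $d_h(x,y)<0.9n\ell(h)$ for all $h\in\calA$, then $x=y$.
\item If $d(\bar x,\bar y)=d(x,y)$, then $d_h(x,y)\leq0.51n\ell(h)$ for all $h\in\calA$.
\item If $d_h(x,y)\leq0.3n\ell(h)$ for all $h\in\calA$, then $d(\bar x,\bar y)=d(x,y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal R$ consist of the shortest words in the conjugacy classes of the elements $h^n$, $h\in\calA$. If $R\in\mathcal R$ represents $h^n$, then $|R|=n\ell(h)+O(1)$, and the path from $1$ labelled $R$ lies within $O(1)$ of $A_h$.

Suppose that $U$ is a prefix of $R$ longer than $4\ell(h)$, and that $yUz$ equals a prefix of $R'=(h')^n$, with $|y|,|z|\leq\varepsilon$. The axes of $yhy^{-1}$ and $h'$ then run together, in the same direction, for a length $|U|-O(1)$. By Lemma \ref{lem:pieces} we get $yhy^{-1}=h'$, so $yRy^{-1}=R'$. Hence the pieces of $R$ have length at most $4\ell(h)<10^{-3}|R|$. Lemma \ref{lem:OOS} gives hyperbolicity and, together with (T1), gives (1).

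For (2), we may assume that $\pi_hy$ lies far ahead of $\pi_hx$. By (T1) and (T4),
\[d(x,h^{-n}y)\leq d(x,y)-d_h(x,y)+|d_h(x,y)-n\ell(h)|+O(1).\]
The left side is at least $d(x,y)$, so $d_h(x,y)\leq n\ell(h)/2+O(1)$.

For (3), choose $k\in K$ minimizing $d(x,ky)$. By (2), $d_h(y,ky)\leq0.81n\ell(h)$ for all $h$. Thus $k=1$ by (1).
\end{proof}

\subsection{Extending the walls}
Put $m=\lfloor n/4\rfloor$. Let $h\in\calA$ and $\hs\in\calH$. By (G2), each end of $A_h$ lies eventually inside or eventually outside $\hs$. Say that $\hs$ \emph{points along} $h$ if it contains the forward end but not the backward one. In this case $\partial\hs$ meets $A_h$, and we join $\hs$ by an edge to
\[\hs'=h^m\hs^c.\]
The rule is symmetric, since $\hs'$ points along $h^{-1}$ and $h^{-m}(\hs')^c=\hs$. It defines a $G$-invariant graph with vertex set $\calH$. Its components will be the new walls.

\begin{lemma}\label{lem:chain}
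Let $\hs_0,\dots,\hs_k$ be a path without backtracking in this graph, where $\hs_{i-1}$ points along $h_i$ and $\hs_i=h_i^m\hs_{i-1}^c$. Let $x\in\partial\hs_0$ and $y\in\partial\hs_k$.
\begin{enumerate}
\item For every $i$, the point $\pi_{h_i}y$ lies ahead of $\pi_{h_i}x$, at distance between $(m-12)\ell(h_i)$ and $(m+12)\ell(h_i)$.
\item For every $h\in\calA$ we have $d_h(x,y)\leq0.3n\ell(h)$.
\item The geodesic $[x,y]$ lies in a neighborhood of $\bigcup_i\partial\hs_i$ whose radius does not depend on the path or on $x,y$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $k=0$ use (G2) and (W2). For $k\geq1$, write $A_i,\pi_i,\ell_i$ for the data of $h_i$. Since there is no backtracking, $\langle h_i\rangle\neq\langle h_{i+1}\rangle$. Choose $a_i\in A_i\cap\partial\hs_{i-1}$ and $b_i\in A_i\cap\partial\hs_i$. As $h_i^ma_i\in\partial\hs_i$, conditions (T4) and (G2) place $b_i$ between $(m-2)\ell_i$ and $(m+2)\ell_i$ ahead of $a_i$.

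We claim that $d(\pi_ix,a_i)\leq5\ell_i$. For $i=1$ this is (G2). Assume it for $i$. The points $b_i$ and $a_{i+1}$ both lie in $\partial\hs_i$. So, by (G2) and Lemma \ref{lem:pieces}, $\pi_i(A_{i+1})$ lies within $4\ell_i$ of $b_i$, and $\pi_{i+1}(A_i)$ lies within $4\ell_{i+1}$ of $a_{i+1}$. The first of these sets is far from $\pi_ix$. By (T2), $\pi_{i+1}x$ is within $O(1)$ of the second. This proves the claim. Symmetrically $d(\pi_iy,b_i)\leq5\ell_i$, and (1) follows.

Assertion (2) follows from (1) if $h=h_i^{\pm1}$ for some $i$. Otherwise, consecutive terms of the sequence $x,a_1,\dots,a_k,y$ are at $d_h$-distance at most $4\ell(h)$. Suppose that $d_h(x,y)>20\ell(h)$. Then some $a_i$ is at $d_h$-distance at least $8\ell(h)$ from both $x$ and $y$, so $\pi_h(A_i)$ is at distance at least $5\ell(h)$ from $\pi_hx$ and $\pi_hy$. By (T2), both $\pi_ix$ and $\pi_iy$ are within $O(1)$ of $\pi_i(A_h)$. This set has diameter at most $3\ell_i$, contradicting (1).

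By (T1), $[x,y]$ passes within $5\ell_i+O(1)$ of each $a_i$. The function $\ell$ is bounded on $\calA$. Hence any two consecutive terms of $x,a_1,\dots,a_k,y$ lie within a bounded distance of a single $\partial\hs_i$. The corresponding subsegments cover $[x,y]$, and (3) follows from (W2).
\end{proof}

For a component $W\subseteq\calH$ of the graph, put $\partial W=\bigcup_{\hs\in W}\partial\hs$ and $KW=\bigcup_{k\in K}kW\subseteq\calH$.

\begin{lemma}\label{lem:wall}
There is a partition of $\overline G$ into two sets, which separates $\bar x$ from $\bar y$ exactly when an odd number of members of $KW$ separate $x$ from $y$. The boundary of each of the two sets is the image of $\partial W$. It is quasiconvex in $\overline Y$, uniformly in $W$.
\end{lemma}

\begin{proof}
Let $c(x,y)\in\mathbb Z/2$ be the parity in question. It is $K$-invariant, and $c(x,y)+c(y,z)=c(x,z)$. So $k\mapsto c(x,kx)$ is a homomorphism on $K$ that does not depend on $x$. For the first assertion it suffices to show that $c(x,h^nx)=0$ for $h\in\calA$.

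By (G2), $\langle h^n\rangle$ acts freely on $\calH$. The orbit of $\hs$ contributes to $c(x,h^nx)$ the number of times that the sequence $(h^{ni}x)_{i\in\mathbb Z}$ enters or leaves $\hs$. This number is odd exactly when $\hs$ points along $h$ or $h^{-1}$. The map $\hs\mapsto h^m\hs^c$ matches the orbits in $KW$ pointing along $h$ with those pointing along $h^{-1}$. Hence the total is even.

By Lemma \ref{lem:chain}(1), distinct members of $W$ have disjoint boundaries. By Lemmas \ref{lem:chain}(2) and \ref{lem:lift}(3), the quotient map preserves distances between vertices of $\partial W$. In particular, $k\partial W\cap\partial W=\emptyset$ for $1\neq k\in K$. So an edge lies in the boundary of at most one member of $KW$, which identifies the new boundary. Its quasiconvexity follows from Lemma \ref{lem:chain}(3), since geodesics between vertices of $\partial W$ map to geodesics.
\end{proof}

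\begin{lemma}\label{lem:cub}
The group $\overline G$ is cubulated.
\end{lemma}

\begin{proof}
Consider the halfspaces of Lemma \ref{lem:wall}, two for each set $KW$. They satisfy (W1) and (W2), so it remains to check (W3). Lift a geodesic $[\bar x,\bar y]$ to a geodesic $\gamma=[x,y]$. Lemma \ref{lem:lift}(2) applies to any two vertices of $\gamma$.

Let $\hs$ separate $x$ from $y$, and let $W$ be its component. Call $\hs$ \emph{solitary} if no other member of $KW$ has boundary meeting $\gamma$. Distinct solitary halfspaces give distinct sets $KW$, and each of these separates $\bar x$ from $\bar y$. We bound from below the number $s$ of solitary halfspaces. Call an axis $A_h$, $h\in\calA$, \emph{long} if $d_h(x,y)\geq(m-13)\ell(h)$. Let $N$ be the number of long axes, disregarding orientation.

\smallskip
\textbf{Step 1.} \emph{We have $s\geq\#(x,y)-CN$, with $C$ independent of $\gamma$.}
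Suppose that $\hs$ is not solitary. Choose vertices $p\in\gamma\cap\partial\hs$ and $p'\in\gamma\cap\partial\hs'$, where $\hs'\neq\hs$ and $k\hs'\in W$ for some $k\in K$. For every $h$,
\[d_h(p',kp')\leq d_h(p',p)+d_h(p,kp')\leq0.81n\ell(h).\]
Hence $k=1$ and $\hs'\in W$. Lemma \ref{lem:chain}(1), with $i=1$, gives $h\in\calA$ such that
\begin{equation}\label{eq:block}
\hs\text{ points along }h,\quad\text{and}\quad\pi_hp'\text{ lies at least }(m-12)\ell(h)\text{ ahead of }\pi_hp.
\end{equation}
By (T1), $A_h$ is long. By (G2), $\partial\hs$ meets $A_h$ within $L+O(1)$ of the segment $[\pi_hx,\pi_hy]$, whose length is at most $n\max_{\calA}\ell$. By (W1), each long axis therefore accounts for boundedly many non-solitary halfspaces.

\smallskip
\textbf{Step 2.} \emph{We have $s\geq N$.}
Let $A_g$ be long, oriented so that $\pi_gy$ is ahead of $\pi_gx$. By (W3) and (W1), some halfspace separates two distant points of $A_g$ and has its boundary at distance more than $2L$ from both. By (G2), it or its complement points along $g^{-1}$. Translating by a power of $g$, we find $\hs$ pointing along $g^{-1}$ such that $\pi_g(\partial\hs)$ lies between $10\ell(g)$ and $13\ell(g)$ ahead of $\pi_gx$.

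The path that goes from $x$ to $\pi_gx$ and then backward along $A_g$ misses $\partial\hs$. So does the path from $y$ to $\pi_gy$ and then forward. Thus $\hs$ separates $x$ from $y$.

No other long axis $A_h$ meets $\partial\hs$. Indeed, $\pi_g(A_h)$ would lie between $7\ell(g)$ and $16\ell(g)$ ahead of $\pi_gx$, far from both $\pi_gx$ and $\pi_gy$. Then (T2) would give $d_h(x,y)\leq3\ell(h)+O(1)$. It follows that distinct long axes yield distinct halfspaces. It also follows that \eqref{eq:block} could hold only with $h=g^{-1}$. That is impossible, since no point of $\pi_g(\gamma)$ lies more than $13\ell(g)+O(1)$ behind a point of $\pi_g(\partial\hs)$. So $\hs$ is solitary.

\smallskip
The two steps give $s\geq\#(x,y)/(C+1)$, which tends to infinity with $d(\bar x,\bar y)=d(x,y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quotient}]
By (G2) and Lemma \ref{lem:lift}(1), the commutator $[r_1^k,r_2^k]$ is non-trivial in $\overline G$ for all $k\geq1$. So $\overline G$ is non-elementary. By Lemma \ref{lem:cub}, its quotient by its finite radical is admissible.

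For $g\in\calG\cup B(L)$ and $h\in\calA$ we have $d_h(1,g)\leq6\ell(h)$. For $g\in B(L)$ this is (T1). For $g\in\calG$ it follows from anchoring and Lemma \ref{lem:pieces}, or from (T4) if $h=g^{\pm1}$. Let $b=g^{-1}g'$ with $g,g'\in\calG\cup B(L)$. As $\calA$ is closed under conjugation, $d_h(x,xb)\leq13\ell(h)$ for all $x$ and $h$.

Suppose that $\bar b$ lies in the finite radical. Then $\bar b$ commutes with $\bar r_1^k$ and $\bar r_2^k$ for some $k\geq1$. Since $d_h(br_i^k,r_i^kb)\leq28\ell(h)$ for all $h$, Lemma \ref{lem:lift}(1) shows that $b$ commutes with $r_1^k$ and $r_2^k$ in $G$. Hence $b\in\langle r_1\rangle\cap\langle r_2\rangle=1$.
\end{proof}

\section{Generic elements}

We show that random elements are good, uniformly over many ways of sampling. For a single random walk, estimates of this kind appear in \cite{MS}.

Fix $j\geq2$. A \emph{$j$-sample of length $t$} is a random path $1=x_0,x_1,\dots,x_t$ of one of two types:
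\begin{itemize}
\item a random walk whose step distribution is supported in $B(j)$, with all non-zero weights at least $1/j$;
\item the shortlex geodesic to a uniform element of $B_S(t)$, padded with trivial steps at the end, where $S\subseteq B(j)$ is a symmetric generating set.
\end{itemize}

\begin{lemma}\label{lem:spread}
Let $\calQ$ be a finite set of quasiconvex subgroups of infinite index in $G$. There are $C$ and $\rho<1$ such that, for all $j$-samples and all $a<b\leq t$:
\begin{enumerate}
\item if $Z$ is a set of at most $N$ elements, determined by $x_0,\dots,x_a$, then $\Pr(x_a^{-1}x_b\in Z)\leq CN\rho^{b-a}$;
\item $\Pr\big(x_a^{-1}x_b\in B(r)QB(r)\big)\leq C^{r+1}\rho^{b-a}$ for all $r$ and all $Q\in\calQ$.
\end{enumerate}
\end{lemma}

\begin{proof}
For random walks it suffices to show that $\|\mu^{*k}\|\leq C\rho^k$ on $\ell^2(G/Q)$, for $Q\in\calQ$ and for $Q=1$. The Schreier graph of $Q$ is non-amenable \cite{Kap}. Let $\nu$ be uniform on $\supp\mu$. Some average of convolution powers of $\nu$ dominates a multiple of a symmetric generating measure, and so has norm less than $1$. The spectral radius of a positivity-preserving operator belongs to its spectrum. Hence $\|\nu^{*k}\|<1$ for some $k$. Since $\mu\geq\nu/j$, we get
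\[\|\mu^{*k}\|\leq1-j^{-k}(1-\|\nu^{*k}\|).\]
There are only finitely many possible $\nu$, so the bound is uniform.

For balls, $|B_S(k)|\asymp\omega^k$ for some $\omega>1$ \cite{Coo}, and $|Q\cap B_S(k)|=O(\omega_0^k)$ for some $\omega_0<\omega$ \cite{DFW}. The point $x_a$ determines $x_0,\dots,x_a$. So the event in (1) holds for at most $|B_S(a)|\cdot N\cdot|B_S(t-b)|$ elements, and has probability $O(N\omega^{a-b})$. For (2), take $Z=B(r)QB(r)\cap B_S(b-a)$, which has at most $C^{r+1}\omega_0^{b-a}$ elements.
\end{proof}

\begin{lemma}\label{lem:generic}
Put $L=T^{3/4}$. As $T\to\infty$, the probability that $x_t$ is anchored and $L$-good tends to $1$, uniformly over all $j$-samples of length $t\in[T,T^j]$.
\end{lemma}

\begin{proof}
Let $\calQ$ consist of $\langle r_1\rangle$, $\langle r_2\rangle$, the stabilizers of orbit representatives of $\calH$, and the centralizers of the non-trivial elements of a fixed ball $B(C_1)$, specified below. These centralizers are quasiconvex, and have infinite index because the finite radical is trivial. Put $g=x_t$, $\gamma=[1,g]$ and $\lambda=L/100$. In this proof, \emph{close} means within a distance that does not depend on $T$.

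By Lemma \ref{lem:spread} and a union bound over at most $T^{4j}$ tuples of times, the following hold with probability tending to $1$. Here $c>0$ is a small constant and $B=B(T^{3/5})$.
\begin{itemize}
\item $d(x_a,x_b)\geq c(b-a)$ whenever $b-a\geq\sqrt T$.
\item $x_a^{-1}x_b\notin B(x_{a'}^{-1}x_{b'})^{\pm1}B$ whenever $a'<b'\leq a$ and $b-a\geq T^{2/3}$.
\item $x_a^{-1}x_b\notin BQB$ whenever $Q\in\calQ$ and $b-a\geq T^{2/3}$.
\end{itemize}
By the first item and the Morse lemma, every subpath is at Hausdorff distance $O(\sqrt T)$ from a geodesic with the same endpoints. The middle third of a subsegment of $\gamma$ of length $\lambda$ thus corresponds to a time interval longer than $T^{2/3}$, and disjoint subsegments give disjoint intervals. The other two items now yield:
\begin{enumerate}[label=(\roman*)]
\item no subsegment of $\gamma$ of length $\lambda$ has a translate close to another such subsegment disjoint from it;
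\item no subsegment of $\gamma$ of length $\lambda$ lies close to a left coset of a member of $\calQ$.
\end{enumerate}
We deduce:
\begin{enumerate}[label=(\roman*),start=3]
\item no $f\neq1$ carries a subsegment $\sigma\subseteq\gamma$ of length $10\lambda$ to within $O(1)$ of $\gamma$.
\end{enumerate}
Such an $f$ acts on the parameter of $\sigma$ as a reflection or a shift, up to $O(1)$. A reflection, or a shift by at least $2\lambda$, contradicts (i). Suppose that the shift is less than $2\lambda$ but exceeds a large constant. Then $f$ is loxodromic, and a part of $\sigma$ of length $8\lambda$ lies within $O(1)$ of its axis. A power of $f$ shifts by between $2\lambda$ and $5\lambda$, again contradicting (i). In the remaining case, $f$ moves every vertex $p\in\sigma$ by at most a constant $C_1$, so $p^{-1}fp\in B(C_1)$. Fix one such $p$. For every vertex $q\in\sigma$, the element $p^{-1}q$ lies in one of finitely many right cosets of the centralizer $Q$ of $p^{-1}fp$. So $\sigma$ lies close to $pQ$, contradicting (ii).

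Applying (iii) with $f=g$, we see that the Gromov product of $g$ and $g^{-1}$ at $1$ is at most $11\lambda$. Since $|g|\geq cT$, it follows that $\ell(g)\geq cT/2>L$ and $d(1,A_g)\leq12\lambda$. Moreover, up to $O(1)$, the axis $A_g$ is the concatenation of the translates $g^k\gamma_0$ of a subsegment $\gamma_0\subseteq\gamma$.

Suppose that $\diam\pi_g(fA_g)>L$, and take a segment of length $99\lambda$ along which the two lines run together. Each line has at most one junction of translates of $\gamma_0$ in this segment. So a part of it of length $30\lambda$ runs along both $g^k\gamma_0$ and $fg^{k'}\gamma_0$, for some $k,k'$. By (iii), $g^{-k}fg^{k'}=1$, which proves (G1). Condition (G2) follows in the same way from (ii), since each $\partial\hs$ lies close to a coset of a member of $\calQ$.
\end{proof}

\section{Amenable asymptotic Burnside groups}

\subsection{Creating F\o lner sets}
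The \emph{height} of $H\leq G$ is the maximal number of distinct cosets $g_iH$ for which $\bigcap_ig_iHg_i^{-1}$ is infinite. It is finite if $H$ is quasiconvex \cite{GMRS}, and it is zero exactly when $H$ is finite. The next statement combines height reduction with the malnormal special quotient theorem.

\begin{lemma}[{\cite[Appendix]{Ago}, \cite[\S7]{AGM16}, \cite{Wis}}]\label{lem:AGM}
Let $G$ be a cubulated hyperbolic group, let $H$ be a quasiconvex subgroup of height $k\geq1$, and let $F\subseteq G\setminus H$ be finite. Then $G$ is hyperbolic relative to a finite family $\calP$ of quasiconvex subgroups, each virtually conjugate into $H$, with the following property. There are finite-index subgroups $\dot P\leq P$ such that, for any finite-index normal subgroups $N_P\trianglelefteq P$ contained in $\dot P$:
\begin{enumerate}
\item $\overline G=G/\langle\langle N_P:P\in\calP\rangle\rangle$ is hyperbolic and cubulated;
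\item the image $\overline H$ of $H$ is quasiconvex, has height less than $k$, and is disjoint from the image of $F$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:finite}
Let $G$ be admissible, let $H\leq G$ be quasiconvex of infinite index, and let $E\subseteq G$ be finite. Then $G$ has an admissible quotient into which $E$ injects, and in which $H$ has finite image.
\end{lemma}

\begin{proof}
We induct on the height $k$ of $H$, and may assume that $k\geq1$. Apply Lemma \ref{lem:AGM}, choosing $F$ so that $k$ distinct cosets of $H$ remain distinct. The members of $\calP$ have infinite index.

For $1\neq b\in E^{-1}E$, the normal closure of $b$ is infinite. It therefore contains an element $r_b$ that is loxodromic relative to $\calP$ \cite[Lemma 7.1]{Os16}. By \cite{Os06}, we may add to $\calP$ the maximal elementary subgroups of the $r_b$, one from each conjugacy class. Adding more such subgroups if necessary, assume that there are at least two. Give them trivial filling kernels.

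Since $G$ is residually finite, the $N_P$ can be chosen to avoid any given finite set of non-trivial elements. By the Dehn filling theorem \cite{Os07}, the added subgroups then embed as peripheral subgroups of $\overline G$. Hence $\overline G$ is non-elementary and each $\bar r_b$ has infinite order. In particular, no $\bar b$ lies in the finite radical of $\overline G$.

If $\overline H$ had finite index, its height would equal that index, which is at least $k$. So it has infinite index. Factoring out the finite radical preserves quasiconvexity and infinite index, and does not increase height. The inductive hypothesis now applies.
\end{proof}

\begin{lemma}\label{lem:folner}
Let $G=\langle S\rangle$ be admissible, with $S$ finite. Let $E\subseteq G$ be finite, and let $\varepsilon>0$. Then $G$ has an admissible quotient into which $E$ injects, and which carries a probability measure $\nu$ with $\|s\nu-\nu\|_1<\varepsilon$ for all $s\in S$.
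\end{lemma}

\begin{proof}
Cut a compact special cube complex for a finite-index subgroup of $G$ along an essential hyperplane. This splits the subgroup non-trivially over a quasiconvex subgroup. If the splitting is an amalgam, separability of the edge group gives a map onto a non-trivial amalgam of finite groups. The preimage of a free subgroup of finite index then has a cycle in its induced graph of groups. In either case, some finite-index subgroup $G_1\leq G$ is an HNN extension with a vertex group $A$, a stable letter $z$, and a quasiconvex edge group.

Let $\phi\colon G_1\to\mathbb Z$ be the exponent sum of $z$. Its kernel is the increasing union of the groups
\[H_k=\langle z^iAz^{-i}:|i|\leq k\rangle.\]
Each $H_k$ is the vertex group of an HNN splitting of $\phi^{-1}((2k+1)\mathbb Z)$ over a quasiconvex subgroup. So $H_k$ is quasiconvex \cite[Proposition 1.2]{Bow}, and it has infinite index.

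Let $y_1,\dots,y_q$ represent $G/G_1$. For $s\in S$ we have
\[sy_az^i\ker\phi=y_{a'}z^{i+c}\ker\phi,\]
where $a'$ and $c$ depend only on $s$ and $a$. Fix a large $M$. For large $k$, the finitely many such equalities with $|i|\leq M$ hold with $H_k$ in place of $\ker\phi$. So the uniform measure on $\{y_az^iH_k:a\leq q,\ |i|\leq M\}$ is moved by less than $\varepsilon$ by each $s\in S$.

Apply Lemma \ref{lem:finite} to $H_k$. Push this measure forward to the cosets of the finite image of $H_k$, and spread it uniformly over each coset.
\end{proof}

\subsection{The construction}
Enumerate all laws as $w_2,w_3,\dots$. Choose a sequence $n_2,n_3,\dots$ of integers at least $10^4$, in which each such integer occurs infinitely often. Start with the free group $G_1=F(a,b)$ and $E_1=\{1\}$. Given an admissible quotient $G_{j-1}$ and a finite set $E_{j-1}\subseteq G_{j-1}$, proceed as follows.
\begin{enumerate}[label=(\alph*)]
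\item The group $G_{j-1}$ contains a non-abelian free group, so $w_j$ has a non-trivial value in it. Add this value to $E_{j-1}$.
\item Apply Lemma \ref{lem:folner} with $S=\{a,b\}$, $E=E_{j-1}$ and $\varepsilon=1/j$. Call the quotient $G_j'$.
\item In $G_j'$, fix the data of Section \ref{sec:quot} for the generators $a,b$. Choose $T_j>j$ so large that the probabilities in Lemma \ref{lem:generic} exceed $1-1/j$, that Theorem \ref{thm:quotient} applies with $L=T_j^{3/4}$, and that $B(L)$ contains the image of $E_{j-1}$.
\item Let $\calG_j$ be the set of anchored $L$-good elements of length at most $jT_j^j$. Apply Theorem \ref{thm:quotient} with exponent $n_j$. Call the quotient $G_j$, and let $E_j$ be the image of $E_{j-1}\cup\calG_j$.
\end{enumerate}
Let $G$ be the direct limit of the $G_j$, and put $\calT_n=\mathbb N\cap\bigcup_{n_j=n}[T_j,T_j^j]$. Each $\calT_n$ has upper logarithmic density $1$.

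\begin{proof}[Proof of Theorem \ref{A}]
Every $E_j$ injects into $G$, so $G$ satisfies no law, by (a). The measures from (b) push forward to $G$ and show that it is amenable.

Consider a random walk on $G$. For large $j$, its step distribution lifts to a non-degenerate measure on $G_j'$ that defines a $j$-sample. If $n_j=n$ and $t\in[T_j,T_j^j]$, then the lifted walk lies in $\calG_j$ at time $t$ with probability more than $1-1/j$. This proves (1).

Similarly, a generating set $S$ of $G$ lifts, for large $j$, to a symmetric generating set $S'\subseteq B(j)$ of $G_j'$. For $R\in[T_j,T_j^j]$, the set $\calG_j$ fills more than $1-1/j$ of $B_{S'}(R)$. This ball maps onto $B_S(R)$, and $\calG_j$ injects into $G$. So the image of $\calG_j$ fills more than $1-1/j$ of $B_S(R)$. This proves (2).

For (3), let $F$ be a left F\o lner set. Take a lazy random walk, and choose $k$ with $F\subseteq\supp\mu^{*k}$. For $f\in F$,
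\[\mu^{*k}(f)\,\Pr\big((fX_t)^n\neq1\big)\leq\Pr(X_{t+k}^n\neq1).\]
The right side tends to $0$ as $t+k\to\infty$ in $\calT_n$. Hence, for some $x$, all elements of $Fx$ have order dividing $n$. The set $Fx$ is exactly as left-invariant as $F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The last argument applies to every finite set $F$. So a finite quotient of $G$ has exponent dividing every $n\geq10^4$, and is trivial. The quotient of $G$ by a maximal normal subgroup is therefore an infinite simple amenable group.

A random walk on this quotient lifts to one on $G$: choose finitely many lifts of the steps that generate $G$ as a semigroup, and divide the weights among them. Thus (1) passes to the quotient, and (3) follows from (1) as before.

If $X_t^n=X_t^{n+1}=1$, then $X_t=1$, and the probability of this tends to $0$. Hence $\Pr(X_t^n=1)\to0$ along $\calT_{n+1}$. For a lazy walk the set of partial limits is connected \cite[Lemma 11.2]{GGO}, so it equals $[0,1]$.
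\end{proof}

\section{A finitely presented group with an asymptotic law}

This section is independent of the previous ones.

\subsection{A sparse pairing}
Let
\[V=\mathbb F_2\big[\xi_i^{\pm1},(1+\xi_i)^{-1}:1\leq i\leq20\big].\]
Let $\Theta\cong\mathbb Z^{40}$ be the group of units generated by the $\xi_i$ and the $1+\xi_i$. The groups $V\rtimes\Theta$ and $(V\oplus V)\rtimes\Theta$ are finitely presented \cite{Bau,BS}.

Let $\varphi(v)\in\mathbb F_2$ be the constant term of the Laurent expansion of $v$ at the origin. Each $v\in V$ is uniquely a sum $\sum_\epsilon\xi^\epsilon v_\epsilon^2$ over $\epsilon\in\{0,1\}^{20}$. The \emph{Cartier operator} is $\calC v=v_0$. It satisfies
\begin{equation}\label{eq:adj}
\calC(fv^2)=\calC(f)v,\qquad\varphi(\calC f)=\varphi(f).
\end{equation}
In one variable, $\calC$ sends $1,\ \xi,\ 1+\xi,\ \xi(1+\xi)$ to $1,\ 0,\ 1,\ \xi$. So it maps $\Theta$ into $\Theta\cup\{0\}$, halving exponents up to rounding. Its iterates carry every element of $\Theta$ into one fixed finite set.

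\begin{lemma}\label{lem:sparse}
Let $Z_k$ be a random walk on $\Theta$. Then $\Pr(\varphi(vZ_k^e)\neq0)\leq Ck^{-4}$, uniformly in $v\in\Theta$ and $e\in\{\pm1,\pm2\}$.
\end{lemma}

\begin{proof}
Choose $q=2^r$ with $\sqrt k/2<q\leq\sqrt k$. The differences of steps span a finite-index subgroup of $\mathbb Z^{40}$. So the characteristic function of a step has modulus at most $1-c\,\mathrm{dist}(\cdot,F)^2$, for some finite subset $F$ of the dual torus. By Fourier inversion, $Z_k$ lies in any given residue class modulo $q$ with probability $O(q^{-40})$. The same then holds for $vZ_k^e$.

In one variable, $\varphi(\xi^{-a}(1+\xi)^b)=\binom ba\bmod2$. By Lucas's theorem, this vanishes if $a$ has digit $1$ and $b$ has digit $0$ in some position of their $2$-adic expansions. So $\varphi$ is supported on a proportion at most $(3/4)^{20r}$ of the residue classes. Finally, $(3/4)^{20r}=O(k^{-4})$ because $(3/4)^{10}<2^{-4}$.
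\end{proof}

\subsection{The construction}
Let $H$ be a finitely presented group containing all finitely presented groups \cite{Hig}. Embed $H$ in the derived subgroup of a finitely generated group $H^+$ \cite{NN}. Put $\Lambda=\mathbb F_2[H^+]$, and let $\Omega\ni1$ be a finite symmetric generating set of $H^+$.

We use six \emph{blocks} $p^+,p^-$, grouped into three \emph{components} $p=1,2,3$. Consider the following linear automorphisms of $(V\otimes\Lambda)^6$, whose coordinates $m_i$ are indexed by the blocks.
\begin{itemize}
\item The torus $\Theta^6$ acts by coordinatewise multiplication.
\item For $e\in\{1,2\}$ and $c\in\Theta$, the element $a_p^e(c)$ adds $c\,\sigma_e(m_{p^-})$ to $m_{p^+}$. Here $\sigma_e(v\otimes\lambda)=v^e\otimes\lambda$.
\item For blocks $i,j$ in different components, $\lambda\in\Omega$ and $v,f\in\Theta$, the \emph{transvection} $x_{ij}^\lambda(v,f)$ adds $v\otimes\lambda\varphi(fm_j)$ to $m_i$. Here $\varphi$ is extended to a map $V\otimes\Lambda\to\Lambda$.
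\end{itemize}
We put $x_{ij}^\lambda(v,0)=1$. These automorphisms generate a finitely generated group $\Gamma_0$.

Those of the first two kinds generate a metabelian group $D\cong((V\oplus V)\rtimes\Theta^2)^3$. It is finitely presented. Indeed, each copy of $V$ generates $(V\rtimes\Theta)\times\Theta$ together with $\Theta^2$. Also, $\Theta^2$ acts transitively on the pairs $(a_p^1(c),a_p^2(c'))$, so one relation makes the two copies commute.

The normal closure of the transvections consists of elements $g$ for which the image of $g-1$ lies in $(V'\otimes\Lambda)^6$, with $V'$ finite-dimensional. No non-trivial element of $D$ has this property. So $\Gamma_0$ retracts onto $D$, killing the transvections.

The elements $x_{ij}^\lambda(1,1)$ with $i,j\in\{1^+,2^+,3^+\}$ generate a copy of the elementary group $E_3(\Lambda)$. It contains $\mathrm{diag}(h,1,1)$ for all $h\in[H^+,H^+]$. Hence $H\leq\Gamma_0$.

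In $\Gamma_0$, an element $\theta\in\Theta^6$ conjugates $x_{ij}^\lambda(v,f)$ to $x_{ij}^\lambda(\theta_iv,\theta_j^{-1}f)$. For $a=a_p^e(c)$, the identities \eqref{eq:adj} give
\begin{equation}\label{eq:conj}
a\,x_{ij}^\lambda(v,f)\,a^{-1}=
\begin{cases}
x_{ij}^\lambda(v,f)\,x_{p^+j}^\lambda(cv^e,f)&\text{if }i=p^-,\\
x_{ij}^\lambda(v,f)\,x_{ip^-}^\lambda(v,\calC^{e-1}(fc))&\text{if }j=p^+,\\
x_{ij}^\lambda(v,f)&\text{otherwise.}
\end{cases}
\end{equation}
For blocks $i,j,k$ in three different components,
\begin{equation}\label{eq:st}
x_{ij}^\lambda(v,f)=[x_{ik}^\lambda(v,1),\,x_{kj}^1(1,f)].
\end{equation}

Define $\Gamma$ by taking as generators those of $D$ together with the $x_{ij}^\lambda(1,1)$, and as relators a sufficiently large finite set of relations of $\Gamma_0$. We may thus assume that any finitely many given finitely presented subgroups of $\Gamma_0$ lift to $\Gamma$. In particular, $H\leq\Gamma$, and $\Gamma=N\rtimes D$, where $N$ is the normal closure of the $x_{ij}^\lambda(1,1)$.

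Define the transvections of $\Gamma$ by conjugating these generators by the torus. Finitely many relations ensure that the torus acts on them as it does in $\Gamma_0$. The relations \eqref{eq:conj} and \eqref{eq:st} form finitely many orbits under the torus, because the squares have finite index in $\Theta$. So we may assume that they hold in $\Gamma$.

Call $x_{ij}^\lambda(v,f)$ and $x_{kl}^{\lambda'}(v',f')$ \emph{orthogonal} if $\varphi(fv')=0$ in case $j=k$, and $\varphi(f'v)=0$ in case $l=i$.

\begin{lemma}\label{lem:commute}
If the finite set of relators is large enough, then orthogonal transvections commute in $\Gamma$.
\end{lemma}

\begin{proof}
They commute in $\Gamma_0$. Suppose first that the two transvections have exactly one component $p$ in common. Using the torus, make their parameters outside $p$ equal to $1$.

\smallskip
\textbf{Case 1.} They use different blocks of $p$. Then all four parameters can be made equal to $1$, which leaves finitely many relations.

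\smallskip
\textbf{Case 2.} We have $i=k$ or $j=l$. In $\Gamma_0$, the torus of the common block generates $(V\oplus V)\rtimes\Theta$ together with $x_{ij}^\lambda(1,1)$ and $x_{kl}^{\lambda'}(1,1)$. There are finitely many such subgroups, and they are finitely presented.

\smallskip
\textbf{Case 3.} We have $j=k$, or symmetrically $l=i$. Fix $i,l,\lambda,\lambda'$. Up to conjugation by the torus, the required relation depends only on the block $p^\pm$ and on $c=fv'$. Call it $P^\pm(c)$, and regard $P^-(0)$ as true. Put
\[y=x_{ip^+}^\lambda(1,1),\quad y'=x_{ip^-}^\lambda(1,\calC^{e-1}c),\quad z=x_{p^-l}^{\lambda'}(1,1),\quad z'=x_{p^+l}^{\lambda'}(c,1).\]
By Case 1, $[y,z]=[y',z']=1$. Conjugating the first relation by $a_p^e(c)$ gives $[yy',zz']=1$. Therefore
\[[y,z']=1\iff[y,zz']=1\iff[y',zz']=1\iff[y',z]=1.\]
Taking $e=1$ and $e=2$, we get
\[P^-(c)\iff P^+(c)\iff P^-(\calC c).\]
The iterates of $\calC$ preserve $\varphi$ and lead into a fixed finite set. So finitely many of the relations with $\varphi(c)=0$ imply all of them.

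\smallskip
If the transvections have two components in common, rewrite one of them by \eqref{eq:st}. Each factor is orthogonal to the other transvection and has exactly one component in common with it.
\end{proof}

We fix such a presentation for $\Gamma$.

\subsection{Random walks}
Fix a random walk on $\Gamma$. Write each possible step, and its inverse, in the form $yb$, where $b\in D$ and $y$ is a product of transvections. Let $\mathcal X$ be the finite set of transvections that occur, and call the elements $b$ that occur \emph{letters}. Say that $b\in D$ is \emph{linked} if $bxb^{-1}$ and $x'$ do not commute, for some $x,x'\in\mathcal X$. Let $\tau\colon\Gamma\to D\to\Theta^6$ be the projection.

\begin{lemma}\label{lem:link}
Let $b$ be a product of $M$ factors, each a letter or an element of the torus. Suppose that $k$ of the factors are the letters of independent steps of the walk, and that the others are fixed. Then $\Pr(b\text{ is linked})\leq CMk^{-4}$. The same bound holds if one factor is $\tau(X_k)$ and all the others are fixed.
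\end{lemma}

\begin{proof}
Moving the torus to the right, write $b$ as a product of $O(M)$ elements $a_p^e(c)$, followed by $\tau(b)$. Each $c$ has the form $c_0\alpha_{p^+}\alpha_{p^-}^{-e}$. Here $c_0$ lies in a fixed finite set, and $\alpha$ is the image under $\tau$ of a prefix of the product. Let $\beta$ be the image of the complementary suffix, so that $\tau(b)=\alpha\beta$.

Expand $b\,x_{ij}^\lambda(v,f)\,b^{-1}$ by \eqref{eq:conj}. In each factor, the first parameter is $v\tau(b)_i$ or $c\,(v\tau(b)_{p^-})^e$. The second is $f\tau(b)_j^{-1}$ or $\calC^{e-1}(fc\,\tau(b)_{p^+}^{-1})$. By Lemma \ref{lem:commute} and \eqref{eq:adj}, if $b$ is linked then $\varphi$ is non-zero on an element of the form
\[v_0\,\tau(b)_i^{\pm1},\qquad v_0\,\alpha_{p^+}\beta_{p^-}^{e},\qquad\text{or}\qquad v_0\,\alpha_{p^-}^{-e}\beta_{p^+}^{-1},\]
where $v_0$ lies in a fixed finite set. There are $O(M)$ such expressions. For each of them, either the prefix or the suffix contains at least $k/2$ of the random steps. Condition on the other part and apply Lemma \ref{lem:sparse}.
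\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Condition on the first four walks, and let $u$ now denote the value of the word $u$ on them at time $t$. It is a product of $16t$ steps and inverses of steps, and it lies in $N$ since $D$ is metabelian. So $u$ is a product of conjugates $bxb^{-1}$, where $x\in\mathcal X$ and $b$ ranges over at most $16t$ products of at most $16t$ letters.

Write the steps of the fifth walk as $y_sb_s$, and put $P_s=b_1\cdots b_s$ and $h_s=P_{s-1}y_sP_{s-1}^{-1}$. Then $X_t^{(5)}=h_1\cdots h_tP_t$. With $u'=P_tuP_t^{-1}$, we must show that $u$ commutes with
\begin{equation}\label{eq:goal}
(h_1\cdots h_t)\,u'\,(h_1\cdots h_t)^{-1}.
\end{equation}

By Lemma \ref{lem:link} and a union bound over $O(t^2)$ pairs, the following holds with probability $1-O(t^2\cdot t\cdot t^{-4})$:
\begin{equation}\label{eq:far}
[u,u']=1,\qquad[u,h_s]=1\ \text{ for }s>t/3,\qquad[u',h_s]=1\ \text{ for }s\leq t/2.
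\end{equation}

Next we find a cut time for the fifth walk. Extend its steps to an independent two-sided sequence. For $\theta\in\Theta^6$, consider
\[\Sigma(\theta)=\sum_{k\geq1,\ k'\geq0}\Pr\big(b_{-k}\cdots b_{-1}\,\theta\,b_1\cdots b_{k'}\text{ is linked}\big).\]
By Lemma \ref{lem:link}, the terms are bounded, uniformly in $\theta$, by the summable quantities $C(k+k')^{-3}$. If $\theta$ is an independent copy of $\tau(X_r)$, then by the same lemma the expectation of each term tends to $0$ as $r\to\infty$. By dominated convergence, $\Sigma(\theta)<1$ for some $\theta$. Since the walk is non-degenerate, $\theta$ is a product $g_1\cdots g_q$ of possible steps.

Call $c$ a \emph{cut time} if the steps $c+1,\dots,c+q$ are $g_1,\dots,g_q$, and no product $b_s\cdots b_{s'-1}$ with $s\leq c$ and $s'>c+q$ is linked. By the choice of $\theta$, this has positive probability. By the ergodic theorem, there is a cut time $c\in[t/3,t/2]$ with probability tending to $1$.

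At a cut time we have $h_{c+1}\cdots h_{c+q}=1$, because $\theta\in D$. Also, $h_s$ commutes with $h_{s'}$ whenever $s\leq c$ and $s'>c+q$. Together with \eqref{eq:far}, this shows that the subgroups
\[N_1=\langle u,h_1,\dots,h_c\rangle\qquad\text{and}\qquad N_2=\langle h_{c+q+1},\dots,h_t,u'\rangle\]
commute. The element \eqref{eq:goal} is a conjugate of an element of $N_2$ by an element of $N_1$. It therefore lies in $N_2$, and commutes with $u$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Adi} S. I. Adian, \emph{Random walks on free periodic groups}, Izv. Akad. Nauk SSSR Ser. Mat. 46 (1982).
\bibitem{Ago} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013).
\bibitem{AGM09} I. Agol, D. Groves, J. F. Manning, \emph{Residual finiteness, QCERF and fillings of hyperbolic groups}, Geom. Topol. 13 (2009).
\bibitem{AGM16} I. Agol, D. Groves, J. F. Manning, \emph{An alternate proof of Wise's malnormal special quotient theorem}, Forum Math. Pi 4 (2016).
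\bibitem{ABGK} G. Amir, G. Blachar, M. Gerasimova, G. Kozma, \emph{Probabilistic laws on infinite groups}, arXiv:2304.09144.
\bibitem{ABM} V. S. Atabekyan, A. A. Bayramyan, V. H. Mikaelian, \emph{A continuum of non-isomorphic 3-generator groups with probabilistic law $x^n=1$}, arXiv:2504.20591.
\bibitem{Bau} G. Baumslag, \emph{Subgroups of finitely presented metabelian groups}, J. Austral. Math. Soc. 16 (1973).
\bibitem{BS} R. Bieri, R. Strebel, \emph{Valuations and finitely presented metabelian groups}, Proc. London Math. Soc. 41 (1980).
\bibitem{Bow} B. H. Bowditch, \emph{Cut points and canonical splittings of hyperbolic groups}, Acta Math. 180 (1998).
\bibitem{CS} P.-E. Caprace, M. Sageev, \emph{Rank rigidity for CAT(0) cube complexes}, Geom. Funct. Anal. 21 (2011).
\bibitem{CST} A. Cascioli, S. Shepherd, K. Tent, \emph{A new proof of nonamenability for free Burnside groups of odd exponent}, arXiv:2611.16826.
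\bibitem{Coo} M. Coornaert, \emph{Mesures de Patterson--Sullivan sur le bord d'un espace hyperbolique au sens de Gromov}, Pacific J. Math. 159 (1993).
\bibitem{DFW} F. Dahmani, D. Futer, D. T. Wise, \emph{Growth of quasiconvex subgroups}, Math. Proc. Cambridge Philos. Soc. 167 (2019).
\bibitem{FW} D. Futer, D. T. Wise, \emph{Cubulating random quotients of hyperbolic cubulated groups}, Trans. Amer. Math. Soc. Ser. B 11 (2024).
\bibitem{GMRS} R. Gitik, M. Mitra, E. Rips, M. Sageev, \emph{Widths of subgroups}, Trans. Amer. Math. Soc. 350 (1998).
\bibitem{GG} G. Goffer, B. Greenfeld, \emph{Probabilistic Burnside groups}, arXiv:2306.11204.
\bibitem{GGO} G. Goffer, B. Greenfeld, A. Yu. Olshanskii, \emph{Asymptotic Burnside laws}, arXiv:2409.09630.
\bibitem{HW} F. Haglund, D. T. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008).
\bibitem{Hig} G. Higman, \emph{Subgroups of finitely presented groups}, Proc. Roy. Soc. Ser. A 262 (1961).
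\bibitem{HrW} G. C. Hruska, D. T. Wise, \emph{Finiteness properties of cubulated groups}, Compos. Math. 150 (2014).
\bibitem{Kap} I. Kapovich, \emph{The nonamenability of Schreier graphs for infinite index quasiconvex subgroups of hyperbolic groups}, Enseign. Math. 48 (2002).
\bibitem{KM} S. Krsti\'c, J. McCool, \emph{Presenting $GL_n(k\langle T\rangle)$}, J. Pure Appl. Algebra 141 (1999).
\bibitem{MS} J. Maher, A. Sisto, \emph{Random subgroups of acylindrically hyperbolic groups and random covering results}, Int. Math. Res. Not. (2019).
\bibitem{NN} B. H. Neumann, H. Neumann, \emph{Embedding theorems for groups}, J. London Math. Soc. 34 (1959).
\bibitem{Ol} A. Yu. Olshanskii, \emph{On residualing homomorphisms and $G$-subgroups of hyperbolic groups}, Internat. J. Algebra Comput. 3 (1993).
\bibitem{OOS} A. Yu. Olshanskii, D. V. Osin, M. V. Sapir, \emph{Lacunary hyperbolic groups}, Geom. Topol. 13 (2009).
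\bibitem{Os06} D. V. Osin, \emph{Elementary subgroups of relatively hyperbolic groups and bounded generation}, Internat. J. Algebra Comput. 16 (2006).
\bibitem{Os07} D. V. Osin, \emph{Peripheral fillings of relatively hyperbolic groups}, Invent. Math. 167 (2007).
\bibitem{Os16} D. V. Osin, \emph{Acylindrically hyperbolic groups}, Trans. Amer. Math. Soc. 368 (2016).
\bibitem{Sag} M. Sageev, \emph{Codimension-1 subgroups and splittings of groups}, J. Algebra 189 (1997).
\bibitem{Wis} D. T. Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Studies 209, Princeton, 2021.
\end{thebibliography}

\end{document}
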